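\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{MainTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\level}{\mathfrak l}
\newcommand{\Cf}{\mathcal C}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathsf E}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Dist}{Dist}
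\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Level, covering and tensor growth]{Level, covering, and tensor growth of representations in defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a level to each irreducible representation of a finite quasisimple group of Lie type in its defining characteristic, and show that levels decide when a tensor product contains every irreducible representation. If the levels of the factors have sum less than $1$, then the Steinberg module does not occur. If the sum exceeds an absolute constant after every twist by a field automorphism, then the product contains the whole part of the regular module with the appropriate central character. This determines, up to an absolute constant, the diameter of the modular McKay graph of every nontrivial irreducible representation, in all types, ranks and field sizes. The proof uses leading monomials of products of minors, a probabilistic tiling argument, and Frobenius kernels. As an application, we prove tensor growth theorems for representations of arbitrary size of the groups of Lie type over any fixed field, uniformly in the rank.
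\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper introduces \emph{levels} for the irreducible representations of finite groups of Lie type in their defining characteristic. We use them to solve the covering problem for tensor products of these representations, up to an absolute constant.

Let $\F$ be an algebraically closed field of characteristic $p>0$, and let $\bG$ be a simple simply connected algebraic group of rank $r$ over $\F$. Let $F$ be a Steinberg endomorphism such that $G=\bG^F$ is quasisimple, and put $Z=Z(G)$. We write $q$ for the usual field parameter; for the Suzuki and Ree groups, $q^2$ is an odd power of $p$. When $p=2$ we regard $B_r(q)$ as $C_r(q)$.

Let $\St=L(\la_\St)$ be the Steinberg module. The irreducible $\F G$-modules are the modules $L(\la)$ for which both $\la$ and $\la_\St-\la$ are dominant. We define the \emph{level} of $L(\la)$ by
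$$
\level(L(\la)):=\frac{\hgt\la}{\hgt\la_\St}\in[0,1].
$$
Here $\hgt$ is the linear form with value $1$ on each simple root, except that for the Suzuki and Ree groups it has value $\sqrt p$ on the long simple roots. Twisting by the standard generator $\sigma$ of the group of field automorphisms can change the level when $q\ne p$.

For complex representations, covering is governed by dimension. Larsen and Tiep \cite[\S8]{LT} proved that a product of irreducible characters of a simple group $S$ of Lie type contains every irreducible character once its degree exceeds a fixed power of $|S|$. They also completed the proof of the conjecture of Liebeck, Shalev and Tiep \cite{LiST1,LiST2} that the McKay graph of a nontrivial irreducible character $\chi$ has diameter $O(\log|S|/\log\chi(1))$. Both results rest on character bounds.

Neither statement survives in the defining characteristic. Norris \cite{No} showed that the modular McKay graph of $\SL_n(p)$ for the natural module has diameter $(p-1)(n^2-n)/2$. Walks on such graphs for some groups of small rank are analysed in \cite{BDLT}, and tensor powers of natural modules are considered in \cite[\S5.3]{PG}. Our first main result treats arbitrary irreducible factors for all groups of Lie type.

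\begin{MainTheorem}\label{TA}
There is an absolute constant $C$ with the following property. Let $V_1,\dots,V_k$ be irreducible $\F G$-modules, let $Z$ act on $M=V_1\otimes\dots\otimes V_k$ by the character $\chi$, and put
$$
\ell:=\min_{s\ge0}\ \sum_{j=1}^k\level(V_j^{\sigma^s}).
$$
\begin{enumerate}
\item[{\rm (i)}] If $\ell<1$, then $M$ has no nonzero projective summand. In particular, $\St$ is not a composition factor of $M$.
\item[{\rm (ii)}] If $\ell\ge C$, then $\Ind_Z^G\chi$ is a direct summand of $M$. In particular, every irreducible module with central character $\chi$ occurs in $M$.
\end{enumerate}
\end{MainTheorem}

The hard part of the proof is uniformity in the rank. It is supplied by Theorem~\ref{TLocal}, which finds composition factors whose highest weights are prescribed modulo a power of $p$. The method of multiplying matrix coefficients until their support lies in the centre goes back to Bryant and Kov\'acs \cite{BK}.

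Let $V$ be a nontrivial irreducible $\F G$-module. Its \emph{McKay graph} $\mathcal M(V)$ has the irreducible modules of $G/\ker V$ as vertices, with an arrow $L\to L'$ whenever $L'$ is a composition factor of $L\otimes V$. Put $\level_*(V):=\min_s\level(V^{\sigma^s})$. Our second result (see \S\ref{SSMcKay}) gives the correct form, in defining characteristic, of the two theorems of \cite{LT} quoted above.

\begin{MainTheorem}\label{TB}
\leavevmode
\begin{enumerate}
\item[{\rm (i)}] If the central character of $V$ has order $z$, then
$$
\max\{1/\level_*(V),\,z-1\}\ \le\ \diam\mathcal M(V)\ \le\ C/\level_*(V)+z.
$$
\item[{\rm (ii)}] Let $D(G)$ be the largest dimension of a tensor product of irreducible $\F G$-modules having no summand of the form $\Ind_Z^G\chi$. Then $\log D(G)$ lies between two positive absolute constant multiples of $qr^2\log(r+1)$.
\end{enumerate}
\end{MainTheorem}

For example, for the $a$th exterior power of the natural module of $\SL_n(q)$, where $1\le a\le n/2$, the diameter has order $qn^2/a$. For $\SL_2(2^f)$ and $V=L(\sum_{i\in I}2^i)$, it has order $2^g$, where $g$ is the largest gap between cyclically consecutive elements of $I\subseteq\Z/f\Z$.

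We apply these results to growth. The \emph{Plancherel measure} $|V|$ of a module is the sum of $(\dim L)^2$ over its distinct composition factors $L$. We also write $\|V\|$ for the dimension of the image of the group algebra in $\operatorname{End}_\F(V)$. Thus $\|V\|\ge|V|$, with equality when $V$ is semisimple.

Larsen, Shalev and Tiep \cite{LST} proved that Plancherel measure grows under tensor products of complex representations of groups of Lie type. The modular problem was taken up by Kleshchev, Larsen and Tiep \cite{KLT}, whose paper is our starting point and suggested using an additive level in place of character bounds. They obtain growth in a bounded number of steps for modular representations of the symmetric and alternating groups of degree $n$, provided that the measure is at most $2^{n^{1-\gamma}}$ for a fixed $\gamma>0$. In defining characteristic we obtain growth with no restriction on size.

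\begin{MainTheorem}\label{TC}
For every $q$ there is an integer $k=k(q)$, independent of the type and the rank, such that the following hold for $S=G/Z$ and every nonzero $\F S$-module $V$.
\begin{enumerate}
\item[{\rm (i)}] Either $|V^{\otimes k}|\ge|V|^2$, or the regular module $\F S$ is a summand of $V^{\otimes k}$.
\item[{\rm (ii)}] If $0<\delta\le 1$ and $|V|\le|S|^{1-\delta}$, then $\|V\otimes V\|\ge|V|^{1+\delta/k}$.
\end{enumerate}
\end{MainTheorem}

Theorem~\ref{TC} is proved in \S\ref{SGrowth}. The dependence on $q$ cannot be removed, see Remark~\ref{Rq}. We do not know whether $\|V\otimes V\|$ can be replaced by $|V\otimes V|$ in (ii), and we have not tried to optimize any constant.

\section{Preliminaries}

\subsection{General notation}
All modules are finite-dimensional. We write $A\ll B$, or $B\gg A$, if $A$ is at most an absolute constant times $B$, and $A\asymp B$ if $A\ll B\ll A$.

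For modules of a finite or algebraic group, we write
$$
M\succeq Y
$$
if $Y\otimes Y'$ is a subquotient of $M$ for some module $Y'\neq0$. This relation is transitive. It is preserved by tensor products, restriction and twisting, and it allows us to discard tensor factors.

A \emph{coefficient} of $M$ is a function $g\mapsto\xi(gv)$ with $v\in M$ and $\xi\in M^*$. The span $\Cf(M)$ of the coefficients is stable under translations, and $\Cf(M\otimes M')=\Cf(M)\Cf(M')$. For a finite group, $\dim\Cf(M)=\|M\|$.

We use two simple facts about a list of numbers in $[0,\beta]$ with sum $\Sigma$. First, for $A>0$ it contains $\lfloor\Sigma/(A+\beta)\rfloor$ disjoint \emph{batches}, each with sum in $[A,A+\beta]$. Second, sorting the list in decreasing order and pairing consecutive terms gives disjoint pairs with
\begin{equation}\label{EPair}
\sum_{\text{pairs }\{a,a'\}}\min(a,a')\ \ge\ (\Sigma-\beta)/2.
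\end{equation}

\subsection{Highest weights}\label{SSHW}
Our reference is \cite[Part II]{Ja}. Fix a maximal torus $\bT$, positive roots $\Phi^+$, and the corresponding unipotent group $\bU$. Let $X$ and $Q$ be the weight and root lattices. The simple roots $\al_c$ and fundamental weights $\om_c$ are indexed by the \emph{nodes} $c=1,\dots,r$ in Bourbaki's order, and $\rho=\sum\om_c$. We write
$$
\la=\sum_c\la(c)\om_c,\qquad \supp\la=\{c\mid\la(c)\ne0\}.
$$
A weight is \emph{$p^s$-restricted} if $0\le\la(c)<p^s$ for all $c$, and \emph{restricted} if this holds with $s=1$. The $s$th Frobenius kernels are $\bG_s$ and $\bU_s$, and $M^{(s)}$ is the $s$th Frobenius twist of $M$. The divided powers of root vectors are $e_\al^{(a)}$.

If $\mu$ is $p^s$-restricted and $\nu$ is dominant, then $L(\mu)$ is irreducible over $\bG_s$, and
$$L(\mu+p^s\nu)\cong L(\mu)\otimes L(\nu)^{(s)}.$$
The module $\St_s:=L((p^s-1)\rho)$ is free of rank one over $\Dist(\bU_s)$. The \emph{Cartan product} $L(\la+\la')$ is a composition factor of $L(\la)\otimes L(\la')$.

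We record three standard consequences. In them, $M$ is a $\bG$-module and $\bH$ is the derived group of a standard Levi subgroup.
\begin{enumerate}
\item[(H1)] If $\mu$ is $p^s$-restricted and $M$ has a nonzero $\bU_s$-fixed vector with weight in $\mu+p^sX$, then $M\succeq L(\mu)$. Indeed, that vector generates a $\bG_s$-module with quotient $L(\mu)$.
\item[(H2)] If a Weyl conjugate $w\la$ of a dominant weight $\la$ is dominant for $\bH$, then $L(\la)|_\bH$ has a composition factor with highest weight $w\la$. Indeed, the extremal vector of weight $w\la$ is fixed by $\bU\cap\bH$.
\item[(H3)] Let $\nu$ be a restricted weight of $\bH$, and suppose that $M|_\bH$ has a composition factor with highest weight congruent to $\nu$ modulo $p$. Then $M\succeq L(\mu)$ for a restricted $\mu$ such that $L(\nu)$ is an $\bH_1$-composition factor of $L(\mu)$.
\end{enumerate}

\begin{Lemma}\label{LSub}
Let $\la,\la'$ be dominant, and let $I$ be a set of pairwise non-adjacent nodes such that $\la(c),\la'(c)<p$ for $c\in I$. If $0\le t_c\le\min(\la(c),\la'(c))$ for $c\in I$, then $L(\la+\la'-\sum_{c\in I}t_c\al_c)$ is a composition factor of $L(\la)\otimes L(\la')$.
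\end{Lemma}
\begin{proof}
Consider the weight spaces with weights in $\la+\la'-\sum_{c\in I}\Z\al_c$. By Smith's theorem \cite{Sm}, the claim reduces to the Levi subgroup defined by $I$, and so to $\SL_2$. For $a,a'<p$, the character of the $\SL_2$-module $L(a)\otimes L(a')$ is the sum of the Weyl characters with highest weights $a+a'-2t$ for $0\le t\le\min(a,a')$.
\end{proof}

\begin{Lemma}\label{LMove}
Let $\la,\la'$ be restricted, let $c,c'$ be adjacent nodes, and put $\kappa=-\al_c(c')$. Assume that either $p\nmid\kappa$ and $e=0$, or $p=\kappa=2$ and $e=1$. Then $L(\la)\otimes L(\la')\succeq L(\mu)^{(e)}$ for a restricted $\mu$ with
$$\mu(c')\ge\min(\la(c),\la'(c)).$$
Every node of $\supp\mu$ outside $\supp\la\cup\supp\la'$ is adjacent to $c$.
\end{Lemma}
\begin{proof}
Let $a$ be the minimum, and apply Lemma~\ref{LSub} with $I=\{c\}$. As $t$ runs from $0$ to $a$, the $e$th $p$-adic digit of $\la(c')+\la'(c')+\kappa t$ takes $a+1$ different values. Choose $t$ for which it is at least $a$, and let $\mu$ be the $e$th digit of $\la+\la'-t\al_c$.
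\end{proof}

\subsection{Classical groups}\label{SSClassical}
Let $\bG$ be classical. We use the usual coordinates $\la=(x_1,x_2,\dots)$, so that $\la(c)=x_c-x_{c+1}$ for $c<r$. In type $A$ there are $r+1$ coordinates, taken to be integers and defined up to a common shift. For $n\le r$, the subgroup $\SL_n$ of $\bG$ is the one belonging to the first $n$ coordinates.

Put $\bar c=\min(c,r+1-c)$ in type $A$, and $\bar c=c$ otherwise. Then
\begin{equation}\label{EFund}
\hgt\om_c\asymp r\bar c,\qquad\hgt\rho\asymp r^3,\qquad\dim L(\om_c)\le\binom{2r+1}{\bar c}.
\end{equation}
Call a node $c$ \emph{inner} if $c\le(r+1)/2$ in type $A$, and if $c<r$ in the other types.

Set $r_0=10^5$. For $r\ge r_0$, let $N$ be the power of $2$ with
$$r/256<N\le r/128.$$

\begin{Lemma}\label{LWindow}
Let $r\ge r_0$. There is a set $\mathcal D$ of non-negative integers with $|\mathcal D|\ll1$ and the following properties.
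\begin{enumerate}
\item[{\rm (i)}] For dominant $\la$ and $d\in\mathcal D$, the restriction of $L(\la)$ to $\SL_{64N}$ has a composition factor $L(\la^{[d]})$ with $\la^{[d]}(c)=\la(c+d)$ for $c\le4N-2$, and with $|\supp\la^{[d]}|\le|\supp\la|+1$.
\item[{\rm (ii)}] For each inner node $c$ there is $d\in\mathcal D$ with $c/256\le c-d\le4N-2$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $d_0+4N-2$ be the last inner node. Let $\mathcal D$ consist of $d_0$ and the multiples of $N$ in $[0,d_0]$. For (ii), take the least $d\in\mathcal D$ with $c-d\le4N-2$. Then $d=0$ or $c-d\ge N$.

For (i), let $\la^{[d]}$ consist of the first $64N$ terms of $(x_{d+1},\dots,x_{r+1})$ in type $A$, and of $(x_{d+1},\dots,x_r,-x_d,\dots,-x_1)$ in the other types. These terms are non-increasing, and they are the first coordinates of a Weyl conjugate of $\la$. Now apply (H2).
\end{proof}

\subsection{Coefficients and minors}\label{SSMinors}
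Let $\nu=(x_1,\dots,x_n)$ be a dominant weight of $\SL_n$. The coefficient of $L(\nu)$ from the highest weight vector to itself is the product of the leading principal minors raised to the powers $\nu(c)$. Take two orderings of $\{1,\dots,n\}$, and let $I_c$ and $J_c$ be their initial segments of length $c$. Translating by monomial matrices, we see that
\begin{equation}\label{EFlag}
g\mapsto\prod_{c=1}^{n-1}\det g[I_c,J_c]^{\nu(c)}
\end{equation}
is a coefficient of $L(\nu)$. Here $g[I,J]$ is the submatrix with rows $I$ and columns $J$.

For an $a\times h$ matrix $A$ and $1\le t<a+h$, let $D_t(A)$ be the minor whose main diagonal consists of all cells $(i,j)$ with $i-j=t-h$.

\begin{Lemma}\label{LMinor}
Write $\{1,\dots,n\}=R\sqcup R'$. For $m=1,2,\dots$, take pairwise disjoint sets $R_m\subseteq R$ and $R_m'\subseteq R'$. Take also sets $P_m\subseteq\{1,\dots,n\}$ of size $|R_m|+|R_m'|$, with $\max P_m<\min P_{m+1}$. Put $b_{m,t}=x_i-x_{i'}$, where $i$ and $i'$ are the $t$th and $(t+1)$st elements of $P_m$. Then $L(\nu)$ has a coefficient whose value at $1+A$, for $A$ supported on $R\times R'$, is
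$$
\pm\prod_m\prod_tD_t(A[R_m,R_m'])^{b_{m,t}}.
$$
\end{Lemma}
\begin{proof}
At the positions $P_m$, let the first ordering list $R_m$ increasingly and then $R_m'$ decreasingly. Let the second list $R_m'$ decreasingly and then $R_m$ increasingly. Let the two orderings agree at all other positions.

Then $J_c\cap R\subseteq I_c$ and $I_c\cap R'\subseteq J_c$. Expanding along unit rows and columns gives
$$\det(1+A)[I_c,J_c]=\pm\det A[I_c\setminus J_c,\,J_c\setminus I_c].$$
If exactly $t$ elements of some $P_m$ are at most $c$, where $0<t<|P_m|$, this is $\pm D_t(A[R_m,R_m'])$. For all other $c$ it is $1$. Now use \eqref{EFlag}.
\end{proof}

We order monomials in the entries $a_{ij}$ of $A$ lexicographically, reading the matrix row by row. As is familiar from the theory of determinantal ideals \cite{Stu}, the leading monomial of a minor is then its diagonal term.

The restriction of $\Cf(M)$ to the vector group $\{1+A\}$ is stable under translations, and so under divided partial derivatives. If $\binom bi\ne0$ in $\F$, the $i$th divided derivative in a variable lowers an exponent $b$ of the leading monomial to $b-i$. This gives the following rule.
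\begin{enumerate}
\item[(D)] The set of leading monomials of $\Cf(M)$ on $\{1+A\}$ is closed under replacing any exponent by $0$, and under lowering any exponent which is less than $p$.
\end{enumerate}

\section{Level and highest weights of tensor products}

The aim of this section is the following result on the algebraic group $\bG$.

\begin{Theorem}\label{TLocal}
There is an absolute constant $C_1$ with the following property. Assume that $p\ge5$ or $r\ge r_0$. Let $s\ge1$, and let $\la_1,\dots,\la_k$ be restricted weights with
$$\sum_j\hgt\la_j\ge C_1p^s\hgt\rho.$$
Then there are $\nu\in X$ and $e\in\{0,1\}$, with $e=0$ if $p>2$, such that
$$L(\la_1)\otimes\dots\otimes L(\la_k)\succeq L(\mu)^{(e)}$$
for every $p^s$-restricted weight $\mu\in\nu+Q+p^sX$.
\end{Theorem}

\subsection{Tiling a square}
The height of a weight may be spread over nodes of many different orders of magnitude. To avoid losing a factor $\log r$, we must use all of these scales at once.

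\begin{Proposition}\label{PSquare}
Let $n\ge2$ be a power of $2$. Let $\nu_1,\dots,\nu_k$ be dominant weights of $\SL_{8n}$ such that
\begin{equation}\label{ESquare}
\nu_j(c)<p\ \text{ for all $j$ and all }c\le4n-2,\qquad\sum_j\sum_{c\le4n-2}c\,\nu_j(c)\ge10^4pn^2.
\end{equation}
Let $e_{ij}$ be the root vector in position $(i,n+j)$. Then $\prod_{i,j=1}^ne_{ij}^{p-1}$ acts nontrivially on $\bigotimes_jL(\nu_j)$.
\end{Proposition}
\begin{proof}
Put $\theta=\lfloor p/2\rfloor$. Each $\nu_j$ contributes at most $8pn^2$ to the sum in \eqref{ESquare}. So the weights can be split into two families, each contributing at least $3456pn^2$.

We show that the coefficient space of either family, restricted to the $n\times n$ block in question, has $\prod a_{ij}^\theta$ as a leading monomial. Since $2\theta\ge p-1$, rule (D) and multiplication then give the leading monomial $\prod a_{ij}^{p-1}$. The coefficient of this monomial in the action of $1+A$ is $\prod e_{ij}^{(p-1)}$, so the proposition will follow.

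From now on $j$ runs over one family. Take $R=\{1,\dots,6n\}$ and $R'=\{6n+1,\dots,8n\}$.

\smallskip
\emph{Step 1: scales.} For each power of two $h\le n$, put
$$S_{j,h}=\sum_{c=2h-1}^{4h-2}\nu_j(c).$$
We keep only those $h$ for which $\log_2h$ lies in one class modulo $3$, and call them \emph{scales}. The class can be chosen so that
\begin{equation}\label{EScales}
\sum_{j,h}hS_{j,h}\ge\tfrac1{12}\cdot3456pn^2=288pn^2.
\end{equation}

Suppose that $S_{j,h}\ge\theta$. Cut the interval $[2h-1,4h-2]$ into consecutive pieces, ending a piece as soon as its sum of the numbers $\nu_j(c)$ reaches $\theta$. This gives at least $S_{j,h}/2p$ complete pieces. Shrink each to a minimal interval with sum at least $\theta$. That sum is then at most $\max(p-1,2\theta-2)=p-1$. Keeping every other interval, we obtain $z_{j,h}$ pairwise non-adjacent intervals with sums in $[\theta,p-1]$.

If $S_{j,h}<\theta$, take the single interval $[2h-1,4h-2]$ and put $z_{j,h}=S_{j,h}/\theta$. In both cases
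$$S_{j,h}/4p\le z_{j,h}\le h.$$

\smallskip
\emph{Step 2: tiles.} Choose $u\ge1$ of the intervals belonging to $(j,h)$. Let $P_h$ consist of the positions $c_1$ and $c_2+1$ for each chosen interval $[c_1,c_2]$, together with $h,\dots,2h-2$ and $4h,\dots,5h-2$. Then $|P_h|=2h+2u-2$ and $P_h\subseteq[h,8h)$.

Take any $h$ consecutive columns in $R'$ and any $h+2u-2$ consecutive rows in $R$. In Lemma~\ref{LMinor}, the exponents of $D_h,D_{h+2},\dots,D_{h+2u-2}$ are the sums over the chosen intervals. By (D) we can therefore place, within these $h$ columns, a \emph{tile} of one of two kinds:
\begin{itemize}
\item if $S_{j,h}\ge\theta$, up to $z_{j,h}$ full diagonals, spaced two apart, with exponent $\theta$;
\item if $S_{j,h}<\theta$, one full diagonal with any exponent up to $\theta z_{j,h}$.
\end{itemize}
Moreover, for fixed $j$ we may place one tile for every scale, provided that these tiles use disjoint rows and disjoint columns. The product of the corresponding monomials is a leading monomial of $\Cf(L(\nu_j))$. Tiles belonging to different $j$ may overlap, and their exponents add.

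\smallskip
\emph{Step 3: columns.} For each power of two $h\le2n$, divide $R'$ into $2n/h$ consecutive \emph{$h$-blocks} of length $h$. Choose $t_j\in R'$ independently and uniformly at random. The $2h$-block containing $t_j$ has one half not containing $t_j$; assign $(j,h)$ to this $h$-block. For fixed $j$, the assigned blocks are pairwise disjoint, and each is uniformly distributed.

Let $\zeta$ be the sum of the $z_{j,h}$ assigned to a given $h$-block. Its mean is $m_h=\frac h{2n}\sum_jz_{j,h}$. Since $1-e^{-x}\ge x/2$ on $[0,1]$, independence gives $\mathbb E\,e^{-\zeta/h}\le e^{-m_h/2h}$.

Let $\zeta_h$ be the minimum of $\zeta$ over all $h$-blocks. By Jensen's inequality,
$$
\mathbb E\,\zeta_h\ge-h\log\mathbb E\,e^{-\zeta_h/h}\ge m_h/2-h\log(2n/h).
$$
We have $\sum_hh\log(2n/h)\le3n$, and $\sum_hm_h\ge36n$ by \eqref{EScales}. So we can fix the $t_j$ with $\sum_h\zeta_h\ge15n$. Since $\sum_hh\le2n$, there are integers $y_h\ge0$ such that
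$$
\sum_hy_h=n,\qquad y_h\le\zeta_h/2-2h\quad\text{whenever }y_h>0.
$$

\smallskip
\emph{Step 4: rows.} For each $h$ with $y_h>0$, reserve a band of $2y_h+2h$ consecutive rows. These bands fit disjointly into $R$. In the band for $h$, mark $y_h$ consecutive even rows, leaving at least $h-1$ rows on either side.

Fix an $h$-block. Its cells in marked rows and even columns lie on at most $y_h+h/2$ diagonals, spaced two apart. Within the block, these diagonals stay inside the band. Combine the tiles of the second kind assigned to the block into groups of total exponent between $\theta$ and $2\theta$. Together with the tiles of the first kind, they suffice to give exponent exactly $\theta$ to at least $\zeta_h/2-1$ diagonals. As $\zeta_h/2-1\ge y_h+h/2$, we can cover all the required diagonals.

For each $j$, the tiles used lie in different bands and in disjoint blocks, so Step~2 applies. Multiply over $j$, and use (D) to delete all cells outside the $n$ marked rows and the $n$ even columns. The leading monomial is now $\prod a_{ij}^\theta$ on this $n\times n$ submatrix. Setting the other variables equal to zero does not change it. Finally, conjugation by a monomial matrix moves the submatrix to the standard position and preserves the order of its rows and columns.
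\end{proof}

\subsection{Large restricted weights}

\begin{Proposition}\label{PLarge}
Let $\bG$ be classical, and let $n\ge2$ be a power of $2$ with $8n\le r$. Suppose that $L(\nu_j)$ is a composition factor of $L(\la_j)|_{\SL_{8n}}$ for each $j$, and that \eqref{ESquare} holds. Then $\bigotimes_jL(\la_j)\succeq L(\mu)$ for a restricted weight $\mu$ with
$$
\sum_c\mu(c)\min(\bar c,n)\ge(p-1)n^2/4.
$$
\end{Proposition}
\begin{proof}
Put $M=\bigotimes_jL(\la_j)$ and $\Lambda=\F[e_{ij}]/(e_{ij}^p)$. The group $\SL_n$ acts on $\Lambda$ through the index $i$ and fixes $\hat e=\prod e_{ij}^{p-1}$. Grade $M$ by the cocharacter $(1^n,(-1)^n,0,\dots,0)$, which centralizes $\SL_n$. By Proposition~\ref{PSquare}, $\hat e$ is nonzero on some graded piece $M'$. Let $M''$ be its kernel there, and put $Y=M'/M''$.

The kernel of the action map $\Lambda\otimes M'\to M$ is graded. Multiplying a homogeneous element of the kernel by the monomials of complementary degree shows that it lies in $\Lambda\otimes M''$. Hence $\Lambda\otimes Y$ is a subquotient of $M|_{\SL_n}$.

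For any $b_1,\dots,b_n\in[0,p-1]$, the element
$$\prod_{j=1}^ne_{1j}^{p-1}\cdots e_{j-1,j}^{p-1}\,e_{jj}^{b_j}\in\Lambda$$
is fixed by the upper unitriangular group. The weights of these elements represent all classes modulo $p$. Tensoring with a highest weight vector of $Y$, we see that $M|_{\SL_n}$ has a composition factor with highest weight congruent to $(p-1)\rho_n$, where $2\rho_n=(n-1,n-3,\dots,1-n)$.

By (H3), $M\succeq L(\mu)$ for a restricted $\mu$ such that $L(\mu)$ has the Steinberg module of $(\SL_n)_1$ as a composition factor. So two weights of $L(\mu)$ differ by $2(p-1)\rho_n$. The scalar product of this difference with $\xi=(1^{n/2},(-1)^{n/2},0,\dots,0)$ is $(p-1)n^2/2$.

On the other hand, each weight of $L(\mu)$ is a sum containing $\mu(c)$ weights of $L(\om_c)$ for each $c$. The scalar product of $\xi$ with a weight of $L(\om_c)$ has absolute value at most $\min(\bar c,n)$. The inequality follows.
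\end{proof}

\subsection{Products of root vectors}
Fix $s\ge1$ and an order on $\Phi^+$. For $\Psi\subseteq\Phi^+$, put $e_\Psi=\prod_{\al\in\Psi}e_\al^{(p^s-1)}$.

\begin{Lemma}\label{LGlue}
Let $M$ and $M'$ be tensor products of irreducible $\bG$-modules.
\begin{enumerate}
\item[{\rm (i)}] Suppose that a real linear form is negative on $\Psi$ and positive on $\Psi'$. If $e_\Psi M\ne0$ and $e_{\Psi'}M'\ne0$, then $e_{\Psi\cup\Psi'}(M\otimes M')\ne0$.
\item[{\rm (ii)}] If $e_{\Phi^+}$ is nonzero on both $M$ and $M'$, then there is $\nu\in X$ such that $M\otimes M'\succeq L(\mu)$ for all $p^s$-restricted $\mu\in\nu+Q+p^sX$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) Take weight vectors $v,v'$ with $e_\Psi v\ne0$ and $e_{\Psi'}v'\ne0$. Then
$$
e_{\Psi\cup\Psi'}(v\otimes v')=\sum_{(a_\al)}\Big(\prod_\al e_\al^{(a_\al)}\Big)v\otimes\Big(\prod_\al e_\al^{(p^s-1-a_\al)}\Big)v'.
$$
The linear form attains its minimum on $\sum a_\al\al$ at exactly one tuple. The corresponding term is $e_\Psi v\otimes e_{\Psi'}v'$, and it cannot cancel.

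(ii) Take a weight vector $v$ with $e_{\Phi^+}v\ne0$. By the same expansion, $e_{\Phi^+}(v\otimes v')\neq0$ for every nonzero weight vector $v'\in M'$. This vector is fixed by $\bU_s$, since $e_{\Phi^+}$ spans the highest weight space of $\Dist(\bU_s)$. The module $M'$ contains a free $\Dist(\bU_s)$-module generated by a weight vector. So its weights represent all classes modulo $p^sQ$ in a coset of $Q$. Now apply (H1).
\end{proof}

\subsection{Proof of Theorem~\ref{TLocal}}
Suppose first that $r<r_0$, so that $p\ge5$. Some node $c_0$ has $\sum_j\la_j(c_0)\ge C_1p^s$. Split the weights into $r$ batches, indexed by the nodes, each with sum at least $C_1p^s/r-p$ at $c_0$.

In the batch indexed by $c$, apply \eqref{EPair} and Lemma~\ref{LMove} repeatedly along the path from $c_0$ to $c$ in the Dynkin diagram. If $C_1$ is large enough, we obtain restricted weights with sum at least $2p^s+p$ at $c$. Pair these once more, apply Lemma~\ref{LSub}, and take Cartan products. This gives a weight $\nu$ such that
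$$\bigotimes_jL(\la_j)\succeq L\Big(\nu-\sum_ct_c\al_c\Big)\qquad\text{whenever }0\le t_c<p^s\text{ for all }c.$$
The theorem follows in this case.

Now let $r\ge r_0$, so that $\bG$ is classical.

\smallskip
\emph{Step 1: large weights.} By \eqref{EFund}, $\sum_{j,c}\bar c\,\la_j(c)\gg C_1p^sr^2$. We may assume that the same holds for the sum over inner nodes. In type $A$, apply the graph automorphism if necessary. In the other types, if the node $r$ gives more than half of the sum, move its contribution to the adjacent node by \eqref{EPair} and Lemma~\ref{LMove}. This is the only place where the twist $e$ arises, and we suppress it from now on.

By Lemma~\ref{LWindow}, there is $d$ with
$$\sum_j\sum_{c\le4N-2}c\,\la_j^{[d]}(c)\gg C_1p^sN^2.$$
Restrict to $\SL_{8N}$, form batches, and apply Proposition~\ref{PLarge} with $n=N$. We may thus replace the $\la_j$ by $\gg C_1p^{s-1}$ restricted weights $\mu$, each satisfying
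$$\sum_c\mu(c)\ge(p-1)N/4\ge pr/2048.$$
Call such a weight \emph{large}. With $\eta=10^{-4}$, a large weight has $\mu(c)\ge\eta p$ for at least $\eta r$ nodes $c<r$.

\smallskip
\emph{Step 2: a subgroup of proportional rank.} Let $m$ be the largest even integer with $m+2\le\eta r$. Let $\bH'\supset\bH$ be the classical subgroups of the same type as $\bG$ on the last $m+1$ and the last $m$ coordinates. Denote the first $m$ simple roots of $\bH'$ by $\beta_1,\dots,\beta_m$.

A large weight has a subsequence of $m+2$ coordinates whose first, third, \dots, $(m+1)$st differences lie in $[\eta p,p-1]$. Drop either the last or the first of these coordinates, and use (H2). We get an $\bH'$-composition factor whose highest weight has entries in $[\eta p,p-1]$ at all odd nodes up to $m$, or at all even nodes up to $m$, as we prefer.

Form $2\lceil p^{s-1}/\eta\rceil$ pairs of large weights such that the sum of each pair has integer coordinates. Use the odd nodes for half of the pairs and the even nodes for the others. Let $M_0$ be the tensor product of the modules involved. By Lemma~\ref{LSub} and Cartan products, there is an integer vector $\nu_0$ such that $M_0|_{\bH'}$ has composition factors with all the highest weights
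$$\nu_0-\sum_{i=1}^mt_i\beta_i,\qquad0\le t_i<p^s.$$

The last $m$ coordinates of these weights run through $(\Z/p^s\Z)^m$. Also, $(p^s-1)\rho_\bH$ has integer coordinates, since $p$ is odd in type $B$. Hence $M_0|_\bH\succeq\St_s$, and $\Dist((\bU\cap\bH)_s)$ acts faithfully on $M_0$. Conjugating by permutations of the coordinates, we conclude that $e_\Psi M_0\ne0$ whenever the roots in $\Psi\subseteq\Phi^+$ together involve at most $m$ coordinates. The construction of $M_0$ used $\ll p^{s-1}$ large weights.

\smallskip
\emph{Step 3: all positive roots.} Divide the coordinates into a bounded number of intervals of length at most $m/2$. Let $\pi$ be the linear map which sums the coordinates over each interval. It sends every positive root to zero or to a lexicographically positive vector. The nonzero images therefore lie on a bounded number of rays which span a pointed cone. By removing extreme rays one at a time, we can order these rays so that for each of them some linear form $\varphi$ is negative on it and positive on all later ones.

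Partition $\Phi^+$ into sets $\Psi_1,\dots,\Psi_t$ as follows. First take the preimages of the rays, in the chosen order. Then, for each interval, take the roots in $\ker\pi$ supported on that interval. We have $t\ll1$, and each $\Psi_i$ involves at most $m$ coordinates.

For each $i$, some linear form is negative on $\Psi_i$ and positive on all later sets. For a ray, use $\varphi\circ\pi+\varepsilon\hgt$ with $\varepsilon>0$ small. The remaining sets span independent subspaces, and on them we use $\pm\hgt$.

By Step~2 and Lemma~\ref{LGlue}(i), $e_{\Phi^+}$ is nonzero on a tensor product of $t$ modules of the form $M_0$. If $C_1$ is large enough, there are enough large weights to form two such products. Lemma~\ref{LGlue}(ii) completes the proof.\qed

\section{Covering for finite groups of Lie type}

We use the following facts from \cite[\S\S11--13]{Ste}. Let $\Fr$ be the split $p$-Frobenius of $\bG$. For the Suzuki and Ree groups, let $\sigma$ be the special isogeny with $\sigma^2=\Fr$, and put $b=\sqrt p$. In all other cases put $\sigma=\Fr$ and $b=p$. We may assume that $F$ is the product of $\sigma^f$ and a graph automorphism, where $q=b^f$.

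Our normalization gives $\hgt\circ\,\sigma^*=b\hgt$. Since $\la_\St=F^*\rho-\rho$, we have $\hgt\la_\St=(q-1)\hgt\rho$. Each irreducible $\F G$-module has the form
\begin{equation}\label{EDigits}
L(\la)=\bigotimes_{i=0}^{f-1}L(\la^i)^{\sigma^i},\qquad\hgt\la=\sum_ib^i\hgt\la^i,
\end{equation}
where the \emph{digits} $\la^i$ and the weights $\sigma^*\rho-\rho-\la^i$ are dominant. In particular, the digits are restricted. Twisting by $\sigma$ permutes the numbers $\hgt\la^i$ cyclically.

Let $T$, $U$, $B$, $B^-$ be the groups of $F$-fixed points of $\bT$, $\bU$, $\bT\bU$ and the opposite Borel subgroup.

\subsection{Functions on a Sylow subgroup}
Grade $\F[\bU]=\F[x_\al\mid\al\in\Phi^+]$ by $\deg x_\al=\hgt\al$. Let $\mathfrak k$ be the ideal generated by the functions $F^*x_\al$. It defines the scheme-theoretic kernel of $F$ on $\bU$.

\begin{Lemma}\label{LSylow}
\leavevmode
\begin{enumerate}
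\item[{\rm (i)}] If $W$ is a graded subspace with $W+\mathfrak k=\F[\bU]$, then every function on $U$ is the restriction of an element of $W$.
\item[{\rm (ii)}] The polynomials of degree less than $2\hgt\la_\St$ do not give all functions on $U$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The function $F^*x_\al$ is homogeneous of degree $q\hgt\al$ and agrees with $x_\al$ on $U$. So a homogeneous element of $\mathfrak k$ agrees on $U$ with a polynomial of smaller degree. By induction, every polynomial of degree at most $d$ agrees on $U$ with an element of $W$ of degree at most $d$. This proves (i).

We have $\mathfrak k=(x_\al^{q_\al}\mid\al\in\Phi^+)$, where the $q_\al$ are powers of $p$ with $\prod q_\al=|U|$ and $\sum q_\al\al=F^*(2\rho)$. Let $W$ be spanned by the monomials outside $\mathfrak k$. By (i), they form a basis of the functions on $U$. One of them has degree $2\hgt\la_\St$, so (ii) follows from the first paragraph.
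\end{proof}

\begin{proof}[Proof of Theorem~\ref{TA}(i)]
Write $V_j=L(\la_j)$. If $M$ has a nonzero projective summand, then $\Cf(M)$ gives all functions on $U$. The coefficients of $M$ have degree at most $2\sum_j\hgt\la_j$ on $\bU$. Hence $\sum_j\level(V_j)\ge1$ by Lemma~\ref{LSylow}(ii). The same applies to every twist $M^{\sigma^s}$. Finally, $\St$ is projective and injective, so it is a summand whenever it is a composition factor.
\end{proof}

\subsection{Full modules}
Let $Y$ be a tensor product of irreducible $\bG$-modules. Let $\xi\in Y^*$ be the coordinate along the highest weight line which vanishes on the other weight spaces. Define
$$\W(Y)=\{u\mapsto\xi(uy)\mid y\in Y\}\subseteq\F[\bU].$$
This space is graded and stable under right translations, and $\W(Y\otimes Y')=\W(Y)\W(Y')$.

For a finite subgroup scheme $K\le\bU$, call $Y$ \emph{full for $K$} if the highest weight of $Y$ is strictly dominant and $\W(Y)\to\F[K]$ is surjective. For example, $\St_1$ is full for $\bU_1$ and $\St$ is full for $U$. Indeed, each is free of rank one with the highest weight line as socle, so its map to $\F[K]$ is injective, and hence bijective.

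\begin{Lemma}\label{LFullProd}
Let $b=p$. If $Y_0,\dots,Y_{f-1}$ are full for $\bU_1$, then $Y=\bigotimes_iY_i^{(i)}$ is full for $U$.
\end{Lemma}
\begin{proof}
By the graded Nakayama lemma, $\F[\bU]=\W(Y_i)\cdot\Fr^*\F[\bU]$ for each $i$. Iterating, we get $\F[\bU]=\W(Y)\cdot(\Fr^f)^*\F[\bU]$. Thus $\W(Y)+\mathfrak k=\F[\bU]$, and Lemma~\ref{LSylow}(i) applies.
\end{proof}

\begin{Lemma}\label{LFour}
Let $M$ be an $\F G$-module on which $Z$ acts by $\chi$. If $M\succeq Y_0\otimes Y_1\otimes Y_2\otimes Y_3$ over $G$, with each $Y_i$ full for $U$, then $\Ind_Z^G\chi$ is a summand of $M$.
\end{Lemma}
\begin{proof}
The highest weight coefficient $\phi_0$ of $Y_0$ has support $B^-U$ in $G$, by strict dominance. For $i=1,2,3$, choose a coefficient $\phi_i(g)=\xi(gy_i)$ of $Y_i$ whose restriction to $U$ is the indicator function of the identity. As $\xi$ is an eigenvector for $B^-$, the support of $\phi_i$ meets $B^-U$ exactly in $B^-$.

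Let $w\in G$ represent the longest element of the Weyl group, and let $u\in U$ be regular unipotent. Put
$$\phi(g)=\phi_0(g)\,\phi_1(g)\,\phi_2(w^{-1}gw)\,\phi_3(u^{-1}gu).$$
Then $\phi(1)\ne0$. Suppose that $\phi(g)\ne0$. The first two factors give $g\in B^-$. Then $w^{-1}gw\in B$, so the third factor gives $g\in T$. Now $u^{-1}gu\in gU$, so the fourth gives $u^{-1}gu=g$. Hence all simple roots are trivial on $g$, that is, $g\in Z$.

Write $\phi(g)=\xi'(gv)$ with $v\in\bigotimes Y_i$. As $g$ and $h$ run over a transversal to $Z$, the matrix $(\phi(h^{-1}g))$ is diagonal and invertible. So the vectors $gv$ are linearly independent, and they span a module induced from $Z$. It follows that $\Ind_Z^G\chi$ is a subquotient of $M$. It is projective because $p\nmid|Z|$, so it is a summand.
\end{proof}

\begin{Proposition}\label{PBatch}
There are absolute constants $d\ge2$ and $C_2$ with the following property. Let $\la_1,\dots,\la_k$ be restricted, and put $M=\bigotimes_jL(\la_j)$ and $x=\sum_j\hgt\la_j/\hgt\rho$.
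\begin{enumerate}
\item[{\rm (i)}] If $p\le3$ and $x\ge C_2$, then $M\succeq\St_1^{(d)}$.
\item[{\rm (ii)}] If $p\ge5$ and $x\ge C_2p^2$, then $M\succeq\St_1^{(1)}$.
\item[{\rm (iii)}] If $p\ge5$ and $x\ge C_2p$, then $M\succeq Y$ for some $Y$ which is full for $\bU_1$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Every coset of $Q$ contains a weight $\om$ which is zero or minuscule, and hence restricted. Also, $p^i(p-1)\rho\in Q$ for $i\ge1$. So (ii) follows from Theorem~\ref{TLocal} with $s=2$ and $\mu=\om+p(p-1)\rho$. For any fixed $d\ge2$, the case $r\ge r_0$ of (i) follows in the same way, with $s=d+1$ and $\mu=\om+p^{d-e}(p-1)\rho$.

For $p\le3$ and $r<r_0$, there are only finitely many root systems and nonzero restricted weights $\la$. The scheme-theoretic kernel of $\bG$ on $L(\la)$ is finite. Choose $d\ge2$ such that its identity component always lies in $\bG_d$. The centre acts trivially on $\St_1^{(d)}$, so this module factors through the image of $\bG$ in $\SL(L(\la))$. The coordinate ring of that image is generated by $\Cf(L(\la))$. Therefore $\St_1^{(d)}$ is a composition factor of some tensor power of $L(\la)$. If $C_2$ is large, some nonzero $\la$ occurs sufficiently often among the $\la_j$. This proves (i).

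For (iii), apply Theorem~\ref{TLocal} with $s=1$. If $p\nmid|X/Q|$, we get $M\succeq\St_1$. Otherwise $\bG=\SL_n$ with $p\mid n$. Each of $\om_1$ and $\om_{n-1}$ generates the group $X/(Q+pX)$ of order $p$. Using three batches, we get $M\succeq Y=L(\mu)\otimes L(\mu')\otimes L(\mu'')$, where
$$
\mu=(p-1)\rho-a\om_1,\qquad\mu'=(p-1)\rho-a'\om_{n-1},\qquad\mu''=(p-1)\om_1+a''\om_{n-1}
$$
for some $a,a',a''\in[0,p-1]$. The highest weight of $Y$ is strictly dominant.

We work in $\F[\bU_1]=\F[u_{ij}\mid i<j]/(u_{ij}^p)$. The highest weight vector of $L(\mu)$ generates a Steinberg module for the Levi subgroup on the last $n-1$ coordinates. So the image of $\W(L(\mu))$ contains all monomials in the $u_{ij}$ with $i>1$. Likewise, the image of $\W(L(\mu'))$ contains all monomials in the $u_{ij}$ with $j<n$. Finally, take the natural first ordering in \eqref{EFlag}, with $J_1=\{n\}$ and $J_{n-1}=\{1,\dots,n-2,n\}$. This shows that $u_{1n}^{p-1}u_{n-1,n}^{a''}\in\W(L(\mu''))$.

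Hence the image of $\W(Y)$ contains $\prod u_{ij}^{p-1}$. This element has top degree, so it generates the free rank one $\Dist(\bU_1)$-module $\F[\bU_1]$. Thus $Y$ is full.
\end{proof}

\subsection{Proof of Theorem~\ref{TA}(ii)}
Write $\Fr=\sigma^\kappa$, so that $\kappa\in\{1,2\}$. The $\F G$-module $P_i:=\St_1^{\sigma^i}$ depends only on $i\in\Z/f\Z$. Cartan products give $P_i^{\otimes p}\succeq P_{i+\kappa}$, which lets us carry from one digit to the next.

\begin{Lemma}\label{LCarry}
Let $y_i$, for $i\in\Z/f\Z$, be non-negative integers, and put $E_i=\sum_{t\ge0}p^{-t}y_{i-\kappa t}$. Then
$$\bigotimes_iP_i^{\otimes y_i}\succeq\bigotimes_{i:\,E_i\ge9}P_i^{\otimes4}.$$
\end{Lemma}
\begin{proof}
As long as some $y_j\ge p+4$, lower $y_j$ by $p$ and raise $y_{j+\kappa}$ by $1$. This process terminates. If a move is ever made at $i$, then $y_i\ge4$ at the end. A move at $j\ne i$ does not change $E_i$. So if no move is made at $i$, then at the end $y_i\ge E_i-(p+3)/(p-1)\ge E_i-5$.
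\end{proof}

Let $\la_j^i$ be the digits of $V_j$, and put $\ell_i=\sum_j\hgt\la_j^i/\hgt\rho$ for $i\in\Z/f\Z$. Each summand is at most $p-1$. By \eqref{EDigits}, for $0\le i<f$ we have
\begin{equation}\label{EHyp}
\sum_{t\ge0}b^{-t}\ell_{i-t}=\frac b{q-1}\sum_{t=0}^{f-1}b^{f-1-t}\ell_{i-t}=b\sum_j\level(V_j^{\sigma^{f-1-i}})\ge Cb.
\end{equation}
Put $C_3=C_2+2$ and $C=20C_3$.

\smallskip
\emph{Case 1: $p\le3$.} Form batches among the $i$th digits and apply Proposition~\ref{PBatch}(i). This gives $M\succeq\bigotimes_iP_i^{\otimes y_i}$ with $y_{i+\kappa d}=\lfloor\ell_i/C_3\rfloor$.

If $\kappa=1$, then \eqref{EHyp} gives $E_i\ge9$ for all $i$. So $M\succeq\St^{\otimes4}$ by Lemma~\ref{LCarry}.

If $\kappa=2$, split the sum in \eqref{EHyp} according to the parity of $t$. For every $i$ we get
$$\max(E_i,E_{i-1})\ge Cb/2C_3-2\ge9.$$
With $L=L(\sigma^*\rho-\rho)$, we have $P_i=L^{\sigma^i}\otimes L^{\sigma^{i+1}}$ and $\St=\bigotimes_{i<f}L^{\sigma^i}$. So again $M\succeq\St^{\otimes4}$. In both cases Lemma~\ref{LFour} applies.

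\smallskip
\emph{Case 2: $p\ge5$.} Here $b=p$ and $\kappa=1$. If $\ell_i\ge4C_3p$, set aside four batches of $i$th digits, each with sum between $C_2p$ and $C_3p$. By Proposition~\ref{PBatch}(iii), they give the $i$th twists of four modules which are full for $\bU_1$.

Apply Proposition~\ref{PBatch}(ii) to batches of the digits not set aside. This gives $\bigotimes_iP_i^{\otimes y_i}$ with $y_{i+1}\ge\ell_i/(C_3p^2)-2$ for all $i$. If $\ell_i<4C_3p$, then \eqref{EHyp} yields
$$
E_i\ge\frac1{C_3p}\sum_{t\ge1}p^{-t}\ell_{i-t}-3\ge\frac C{C_3}-7\ge9.
$$
So Lemma~\ref{LCarry} provides four copies of $\St_1^{(i)}$ for each such $i$.

For every $i$ we now have the $i$th twists of four modules which are full for $\bU_1$. Lemmas~\ref{LFullProd} and~\ref{LFour} finish the proof.\qed

\subsection{McKay graphs and dimensions}\label{SSMcKay}

\begin{proof}[Proof of Theorem~\ref{TB}]
(i) By Theorem~\ref{TA}(i), the distance from the trivial module to $\St$ is at least $1/\level_*(V)$. Let $\chi$ be the central character of $V$. Each arrow multiplies the central character by $\chi$, so the diameter is at least $z-1$.

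Let $L$ be a vertex with central character $\chi_L$. For $k\ge C/\level_*(V)$, Theorem~\ref{TA}(ii) shows that $L\otimes V^{\otimes k}$ contains $\Ind_Z^G(\chi_L\chi^k)$. Any $z$ consecutive values of $k$ give all central characters of $G/\ker V$. This proves the upper bound.

(ii) We have $\dim L(\la)\le\prod_c(\dim L(\om_c))^{\la(c)}$. So \eqref{EFund} gives
$$\log\dim L(\la)\ll r^2\log(r+1)\hgt\la/\hgt\rho,$$
and this is trivially true for the exceptional types too. Apply it to the digits of the $V_j$. Since $\sum_i\ell_i\le q\ell$, we get $\log\dim M\ll qr^2\log(r+1)\,\ell$. Theorem~\ref{TA}(ii) now gives the upper bound.

For the lower bound, $V=L(\om_1)$ has $\level(V)<1$ and $\level(V)\asymp1/qr^2$, and $\dim V\ge r+1$. Apply Theorem~\ref{TA}(i) to $V^{\otimes k}$, where $k$ is the largest integer less than $1/\level(V)$.
\end{proof}

\section{Tensor product growth in defining characteristic}\label{SGrowth}

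\subsection{Dimension and support}
In this subsection and the next, $r\ge r_0$, and $N$ is as in \S\ref{SSClassical}. The function $\psi(x)=x\log(4r/x)$ is increasing and concave on $(0,r]$. For a dominant weight $\la$, put
$$\E(\la)=\sum_{c\in\supp\la}\psi(\bar c).$$
We need to compare $\E(\la)$ with $\log\dim L(\la)$. The proof of the next lemma uses Strassen's degeneration of matrix multiplication to independent scalar products \cite{Str}.

\begin{Lemma}\label{LStrassen}
Let $n\ge12h$, and let $\nu$ be a dominant weight of $\SL_n$. Then
$$\dim L(\nu)\ge\prod_{c\le h,\ \nu(c)\ne0}(4h/c)^{c/2}.$$
\end{Lemma}
\begin{proof}
For $2\le u\le2h$, put $t_u=\lceil2\sqrt{h/(1+|u-h-1|)}\,\rceil$. Then $\sum t_u\le10h$. Choose disjoint index sets $R$, $K$, $R'$ with $|R|=|R'|=h$ and $K=\bigsqcup_uK_u$, where $|K_u|=t_u$. Number each of $R$ and $R'$ by $1,\dots,h$.

Let $A$ and $A'$ be generic matrices supported on $R\times K$ and $K\times R'$. Take the orderings from the proof of Lemma~\ref{LMinor} for the single pair $(R,R')$, placed in the first $2h$ positions. At $(1+A)(1+A')$, the minors of size at least $2h$ in \eqref{EFlag} equal $1$. So the coefficient \eqref{EFlag} takes the value
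$$\phi(A,A')=\pm\prod_{c<2h}D_c(AA')^{\nu(c)}.$$
The rank of $\phi$, as a tensor in $\F[A]\otimes\F[A']$, is at most $\dim L(\nu)$.

For $y\in K_u$, give $a_{iy}$ the weight $(2i-u)^2$ and $a'_{yj}$ the weight $(2j-u)^2$. Their sum is $2(i-j)^2+2(i+j-u)^2$. So the part of least weight of $(AA')_{ij}$ is
$$\gamma_{ij}=\sum_{y\in K_{i+j}}a_{iy}a'_{yj},$$
and its weight is $2(i-j)^2$. By the rearrangement inequality, the diagonal term of a minor is its unique term of least weight. Hence the part of least weight of $\phi$ is $\pm\prod_{i,j}\gamma_{ij}^{\nu(i-j+h)}$. This is a limit of rescalings of $\phi$, so its rank is at most that of $\phi$.

Different $\gamma_{ij}$ involve disjoint sets of variables. Every positive power of $\gamma_{ij}$ is diagonal in the monomial bases and has rank at least $t_{i+j}$. Finally, for $c\le h$ there are $c$ cells with $i-j+h=c$, and each has $t_{i+j}\ge2\sqrt{h/c}$.
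\end{proof}

\begin{Lemma}\label{LDim}
If $\la$ is $p^s$-restricted, then $\E(\la)\ll\log\dim L(\la)\le2p^s\E(\la)$.
\end{Lemma}
\begin{proof}
By \eqref{EFund}, $\log\dim L(\om_c)\le2\psi(\bar c)$, which gives the upper bound.

For the lower bound, apply Lemma~\ref{LStrassen} with $h=4N$ to each weight $\la^{[d]}$ of Lemma~\ref{LWindow}. If $c/256\le c'\le\min(c,4N)$, then $c'\log(16N/c')\gg\psi(c)$. So the inner nodes contribute $\ll\log\dim L(\la)$ to $\E(\la)$. In type $A$, the other nodes are handled by duality. In the other types, $\la(r)\ne0$ implies that the Weyl orbit of $\la$ has at least $2^{r-1}$ elements.
\end{proof}

\begin{Lemma}\label{LFinite}
Let $M$ be a $\bG$-module with $M\succeq L(\mu)^{(i)}$ for some $i\ge0$. Then $M|_G$ has a composition factor $L$ with $\log\dim L\gg\E(\mu)$.
\end{Lemma}
\begin{proof}
By taking a Cartan product, we see that $M$ has a composition factor $L(\nu)$ with $\supp\nu\supseteq\supp\mu$. Write $\nu=\nu'+q\nu''$ with $\nu'$ being $q$-restricted. Over $G$ we have $L(\nu)\cong L(\nu')\otimes L(\tau\nu'')$, where $\tau$ is a diagram automorphism of order at most $2$. This module has the subquotient $L(\nu'+\tau\nu'')$.

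Repeating this step, we reach a $q$-restricted weight whose support meets every $\tau$-orbit that meets $\supp\mu$. Its value of $\E$ is at least $\E(\mu)/3$. Apply Lemma~\ref{LDim}.
\end{proof}

\subsection{Growth for small support}

\begin{Proposition}\label{PGrow}
For all $p$ and $K$ there is $k_0$ with the following property. If $\la$ is restricted and $1\le|\supp\la|\le r/k_0$, then $L(\la)^{\otimes k_0}\succeq L(\mu)^{(e)}$ for some $e\in\{0,1\}$ and some restricted $\mu$ with $\E(\mu)\ge K\E(\la)$.
\end{Proposition}
\begin{proof}
We first reduce to inner nodes, as in the proof of Theorem~\ref{TLocal}. In type $A$ we may apply the graph automorphism. In the other types, if the node $r$ gives more than half of $\E(\la)$, we apply Lemma~\ref{LMove} to $L(\la)\otimes L(\la)$ and work with the resulting weight. This doubles the number of factors needed and adds at most one node to the support.

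Lemma~\ref{LWindow} then gives an $\SL_{64N}$-composition factor $L(\nu)$ with $\nu(c)<p$ for $c\le4N-2$, with $|\supp\nu|\le3r/k_0$, and with
$$
E:=\sum_{c\in J}\psi(c)\gg\E(\la),\qquad\text{where }J=\supp\nu\cap[1,4N-2].
$$
Let $m\ge4$ be a power of $2$. We find a suitable $\mu$ with $\E(\mu)\gg mE/p$, provided that $k_0$ is large in terms of $m$ and $p$. Taking $m$ large then proves the proposition.

Call a power of two $h\le N$ \emph{dense} if $|\supp\nu\cap[h,8h)|\ge h/4m$. Let $h_0$ be the largest dense $h$, or $0$ if there is none. Then $h_0\le12mr/k_0$, so we may assume that $mh_0\le N$.

\smallskip
\emph{Case 1: the nodes $c<4h_0$ give at least half of $E$.} Then $E\le8h_0\psi(4h_0)$. Put $n=mh_0$. We have
$$\sum_{c\le4n-2}c\,\nu(c)\ge h_0^2/4m=n^2/4m^3.$$
So Proposition~\ref{PLarge} applies to $4\cdot10^4pm^3$ factors. It gives a restricted $\mu$ with $\sum_{c\in\supp\mu}\min(\bar c,n)\ge n^2/4$. Since $\psi(\bar c)\ge\min(\bar c,n)\psi(n)/n$, we get
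$$\E(\mu)\ge n\psi(n)/4\ge mE/32.$$

\smallskip
\emph{Case 2: the nodes $c\ge4h_0$ give at least half of $E$.} If $\nu(1)\ne0$, then $h=1$ is dense. So each of these nodes lies in a set $J_h=J\cap[2h,4h)$ with $h$ not dense. Keep only those non-dense $h$ for which $J_h\ne\emptyset$ and $\log_2h$ lies in one class modulo $3$. Choose the class so that these sets $J_h$ contribute at least $E/6$. Each such $h$ exceeds $4m$.

For $1\le i\le m$ and each such $h$, choose an integer $d_{i,h}\in(h/2,h]$ independently and uniformly at random. These shifts increase with $h$. So for each $i$ there is a strictly increasing map $[1,48N]\to[1,64N]$ which sends $t$ to $t+d_{i,h}$ whenever $h\le t\le4h$. Let $\nu_i$ be the corresponding subsequence of the coordinates of $\nu$.

By (H2) and Cartan products, $L(\nu)^{\otimes m}$ has an $\SL_{48N}$-composition factor with highest weight $\sum_i\nu_i$. The entry of this weight at $t\in[h,4h)$ is
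\begin{equation}\label{EShift}
\sum_{i=1}^m\nu(t+d_{i,h}).
\end{equation}
Fix $i$ and $c\in J_h$, and put $t=c-d_{i,h}$. Since $h$ is not dense, each of the other $m-1$ terms in \eqref{EShift} is nonzero with probability at most $1/2m$. So, with probability at least $1/2$, the sum equals $\nu(c)$ and is prime to $p$. Different pairs $(i,c)$ for which all the other terms vanish give different $t$, and $\psi(t)\ge\psi(c)/4$.

Let $\nu'$ be the restricted weight congruent to $\sum_i\nu_i$ modulo $p$. For some choice of the shifts we have
$$\sum_{t<4N,\ \nu'(t)\ne0}\psi(t)\ge mE/48.$$
Lemma~\ref{LStrassen} gives $\log\dim L(\nu')\gg mE$. By (H3) and Lemma~\ref{LDim}, we obtain a restricted $\mu$ with $2p\,\E(\mu)\ge\log\dim L(\mu)\gg mE$.
\end{proof}

\subsection{Proof of Theorem~\ref{TC}(i)}
We may assume that $V$ has a nontrivial composition factor $L$, since otherwise $|V|=1$. If $r<r_0$, then $\level_*(L)\gg1/q$, and Theorem~\ref{TA} applies. So let $r\ge r_0$.

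Choose a composition factor $L(\la)$ of $V$ for which $x=\E(\la)$ is largest. Then $x\ge1$. Summing over all $q$-restricted weights $\mu$, we have
$$\sum_\mu e^{-q\E(\mu)}\le\prod_c(1+q4^{-q\bar c})\le e.$$
Hence Lemma~\ref{LDim} gives
$$|V|\le\sum_{\E(\mu)\le x}e^{4q\E(\mu)}\le e^{5qx+1}\le e^{6qx}.$$
Some digit $\la^i$ has $\E(\la^i)\ge x/f$. Take $K$ large in terms of $q$, and let $k_0$ be given by Proposition~\ref{PGrow}.

If $|\supp\la^i|>r/k_0$, then $\hgt\la^i\gg r^3/k_0^2$ by \eqref{EFund}. So $\level_*(L(\la))\gg1/qk_0^2$. By Theorem~\ref{TA}, $V^{\otimes k}$ contains the regular module of $S$ once $k$ is large in terms of $q$.

Otherwise, Proposition~\ref{PGrow} and Lemma~\ref{LFinite} show that for every $k\ge k_0$, the module $V^{\otimes k}$ has a composition factor $L'$ with $\log\dim L'\gg Kx/f$. By the choice of $K$, we have $\dim L'\ge e^{6qx}\ge|V|$. So $|V^{\otimes k}|\ge|V|^2$.\qed

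\subsection{Two-step growth}
We use a linear form of Pl\"unnecke's inequality. The argument is that of Petridis \cite{Pe}, as adapted to algebras by Lecouvey \cite[\S4]{Le}; we include it for completeness.

\begin{Lemma}\label{LPl}
Let $S$ be a finite group, let $V\ne0$ be an $\F S$-module, and put $K=\|V\otimes V\|/\|V\|$. Then $\|V^{\otimes k}\|\le K^k\|V\|$ for all $k\ge1$.
\end{Lemma}
\begin{proof}
Put $W=\Cf(V)$. Let $K'\le K$ be the minimum of $\dim AW/\dim A$ over the nonzero subspaces $A\subseteq W$. The function $A\mapsto\dim AW$ is submodular, so a sum of minimizers is a minimizer. The largest minimizer $A$ is therefore stable under translations. As $\F$ is infinite, every nonzero translation-stable space of functions on $S$ is spanned by nowhere vanishing functions.

We claim that $\dim AWW'\le K'\dim AW'$ whenever $W'$ is spanned by nowhere vanishing functions. Write $W'=W''+\F\phi$ with $\phi$ nowhere vanishing, assume the claim for $W''$, and put $A'=\{a\in A\mid a\phi\in AW''\}$. Then $A'W\phi\subseteq AWW''$, so
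\begin{align*}
\dim AWW'&\le\dim AWW''+\dim AW-\dim A'W\\
&\le K'(\dim AW''+\dim A-\dim A')=K'\dim AW'.
\end{align*}
The claim follows by induction. Since $A$ contains a nowhere vanishing function, we get $\dim W^k\le\dim AW^k\le K^k\dim W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TC}(ii)]
Replacing $V$ by its semisimplification preserves $|V|$ and does not enlarge $\Cf(V)$. So we may assume that $\|V\|=|V|$. By part (i),
$$\|V^{\otimes k}\|\ge\min(|V|^2,|S|)\ge|V|^{1+\delta}.$$
Lemma~\ref{LPl} now gives $\|V\otimes V\|\ge|V|^{1+\delta/k}$.
\end{proof}

\begin{Remark}\label{Rq}
Let $S=\mathrm{PSL}_2(p)$ with $p$ large, and let $V=\bigoplus_{0\le i\le\sqrt p}L(2i)$. Then $|V|\asymp|S|^{1/2}$. The coefficients of $V^{\otimes k}$ are polynomials of degree at most $2k\sqrt p$ on the threefold $\SL_2$. Hence $|V^{\otimes k}|\le\|V^{\otimes k}\|\ll k^3|V|$. So neither part of Theorem~\ref{TC} holds with $k$ independent of $q$.
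\end{Remark}

\end{document}
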